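\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inc}{inc}

\title{Flexibility for the three-dimensional Navier--Stokes equations\\ up to the critical exponent}
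\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Any two smooth mean-zero solutions of the unforced Navier--Stokes equations on $\T^3$ can be joined by a weak solution that is continuous in time with values in $W^{1,p}$ for every $p<3/2$, in $L^q$ for every $q<3$, and in $H^s$ for every $s<1/2$. This raises the exponent in the flexibility theorem of Nguyen and Wang from $p=6/5+5\times10^{-5}$ to all $p<3/2$. The three ranges are sharp.
\end{abstract}

\section{Introduction}

On $\T^3=(\R/2\pi\Z)^3$ we consider
\begin{equation}\label{NS}
\cN(u)+\nabla p=0,\qquad \dv u=0,\qquad\text{where }\ \cN(u):=\partial_tu+\dv(u\otimes u)-\Delta u .
\end{equation}
Other viscosities and periods reduce to this case by scaling. Let $L^2_\sigma$ be the space of mean-zero divergence-free fields in $L^2$. A \emph{weak solution} is a distributional solution in $C([0,T];L^2_\sigma)$. No energy inequality is imposed. A class of weak solutions is \emph{flexible} if its pairs $(u(0),u(T))$ are dense in $L^2_\sigma\times L^2_\sigma$.

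\paragraph{Previous results.}
Buckmaster and Vicol \cite{BV} proved nonuniqueness in $C_t(H^\beta\cap W^{1,1+\beta})$ for a small $\beta>0$. Buckmaster, Colombo and Vicol \cite{BCV} joined two strong solutions within such a class. Miao and Zhao \cite{MZ} treated $C_tL^q$ with $q$ slightly larger than $2$. Building on work of Bru\`e, Colombo and Kumar \cite{BCK}, Nguyen and Wang \cite{NW} proved flexibility in $C_tW^{1,p}$ for
\[
p=\tfrac65+5\times10^{-5},
\]
and asked for the largest possible exponent. To our knowledge theirs is the best exponent known.

Sharp results were known for related questions. Cheskidov and Luo proved nonuniqueness in $L^s_tL^\infty_x$ for $s<2$ \cite{CL1}, and in two dimensions in $C_tL^q$ for $q<2$ \cite{CL2}. Cheskidov, Dai and Palasek \cite{CDP} obtained nonuniqueness from smooth data by an instantaneous blow-up, which is not continuous in $L^2$. Hou, Wang and Yang \cite{HWY} and Hou, Qin, Song and Zhang \cite{HQSZ} constructed nonunique Leray--Hopf solutions on $\R^3$ in $L^\infty_tL^q$, $2\le q<3$; those of \cite{HQSZ} also lie in $L^\infty_tL^{3,\infty}$. These solutions start from particular data outside $L^3$. Leray--Hopf solutions cannot form a flexible class, and cannot branch from a smooth solution.

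In the other direction, a weak solution in $C([0,T];L^3)$ is unique in that class and satisfies the energy inequality (\cite{FLT,LM}; see \cite{CL1} for the periodic statement).

\paragraph{New results.}
Set
\[
\cX_T=\bigcap\Big\{C([0,T];W^{s,p}(\T^3)):\ 1\le p<3,\ \ 0\le s<\tfrac3p-1\Big\}.
\]
An element of $\cX_T$ lies in $C_tW^{1,p}$ for all $p<3/2$, in $C_tL^q$ for all $q<3$, and in $C_tH^s$ for all $s<1/2$.

\begin{theorem}\label{main}
Let $0\le t_-<t_+\le T$ and $\delta>0$. Let $u^-$ and $u^+$ be smooth mean-zero solutions of \eqref{NS} on $[0,t_-+\delta]$ and $[t_+-\delta,T]$, respectively. There is a weak solution $u\in\cX_T$ with $u=u^-$ on $[0,t_-]$ and $u=u^+$ on $[t_+,T]$.
\end{theorem}

\begin{corollary}\label{cor}
Let $T>0$.
\begin{enumerate}
\item[(a)] The weak solutions in $\cX_T$ form a flexible class.
\item[(b)] Every smooth datum in $L^2_\sigma$, including $0$, has infinitely many weak solutions in $\cX_T$.
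\item[(c)] Let $s\ge0$ and $1\le p<\infty$. The weak solutions in $C_tW^{s,p}$ form a flexible class if and only if $s<3/p-1$. In particular, flexibility with $\nabla u\in C_tL^p$ holds if and only if $p<3/2$.
\end{enumerate}
\end{corollary}

Part (c) answers the question of \cite{NW}. As in that paper, the solutions are not claimed to be Leray--Hopf solutions.

\paragraph{Outline and credits.}
A vortex ring of radius $r$ and speed $V$ has $W^{s,p}$ norm about $Vr^{3/p-s}$. To reach the critical line we keep both the Reynolds number $Vr$ and the number of rings present at one time below $V^{o(1)}$. The viscous stress of such rings is then only slightly smaller in $L^1$ than the stress they cancel. This is affordable provided the new stress stays concentrated near the rings, where the next rings will be placed. The main tool is Lemma~\ref{conc}. It uses viscosity and fast motion in a Diophantine direction to move errors onto a prescribed moving set, up to an arbitrarily high order. Each stage applies it twice: first to split the stress into rank-one pieces with disjoint supports, and then to construct the wakes of the rings.

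Cancelling a stress by the time average of a travelling vortex of variable size is the idea of \cite{BCK}, adapted to \eqref{NS} in \cite{NW}. Radu and Stevenson \cite{RS} suggested exact smooth rings as building blocks. Lagrangian phases \cite{BDIS}, temporal correctors and linearized steps \cite{BV,CL1,GR}, and finite inner iterations \cite{BMNV} also come from earlier convex integration schemes.

\section{Preliminaries}

In Sections 2--4, $L$ is a large parameter. The constants $c,C$, and those in $\lesssim$ and $\approx$, may depend on one fixed integer ($N$ in Section 3, $m$ in Section 4). They do not depend on $L$, the point, the order of differentiation, the Fourier mode, or the flow being modified. We write $(\nabla v)_{ij}=\partial_jv_i$ and
\[
\cS\psi=2(\dv\psi)I-\nabla\psi-\nabla\psi^T,\qquad\text{so that}\qquad \dv\cS\psi=\curl\curl\psi .
\]

\subsection{Pointwise Gevrey bounds}

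Let $A,\mu_1,\dots,\mu_d$ be positive functions of $d$ variables, with no regularity assumed. We write $f\prec A$ \emph{at scale} $(\mu_1,\dots,\mu_d)$ if, at each point and for all multi-indices $\beta$,
\[
|\partial^\beta f|\le C^{1+|\beta|}\,(|\beta|!)^2\,A\,\mu^\beta .
\]
We write $f\preceq A$ if this holds with $C=1$. For functions of $z=(x,t)$, scale $(\mu,\Gamma)$ means $\mu$ for each space variable and $\Gamma$ for time. The following standard rules hold point by point.

\begin{itemize}
\item[(G1)] If $f\prec A$ and $g\prec B$, then $fg\prec AB$ and $\partial_if\prec\mu_iA$. If also $|f|\gtrsim A$, then $1/f\prec1/A$, and $f^{1/3}\prec A^{1/3}$ for positive $f$.
\item[(G2)] If $g\prec A$ at scale $(\nu_j)$ and $\partial_ih_j\prec\mu_i/\nu_j$ at scale $(\mu_i)$, then $g\circ h\prec A$ at scale $(\mu_i)$.
\item[(G3)] If $\dot X=v(X,t)$ and $v\prec V$ at scale $(\lambda,\lambda V)$, then $\dot X\prec V$ at scale $\lambda V$.
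\end{itemize}
Products follow from Leibniz' rule. For the rest, use Fa\`a di Bruno's formula and the inequality $j!\,n_1!\cdots n_j!\le(n_1+\dots+n_j)!$, valid for $n_i\ge1$. After dividing each derivative of order $n$ by $n!$, the claims reduce to Cauchy's majorant estimates for analytic compositions and analytic ODEs.

Let $f_*(s)=e^{-1/s}$ for $s>0$ and $f_*(s)=0$ otherwise. Cauchy's estimate on a circle of radius $c_\epsilon s$ gives $|f_*^{(j)}|\le C_\epsilon^{j}(j!)^2f_*^{1-\epsilon}$ for each $\epsilon\in(0,1)$. We build all cutoffs, bumps and partitions of unity from $f_*$ in the usual way, for instance $f_*(s)/(f_*(s)+f_*(1-s))$ and $f_*(1-|y|^2)$. Each such $\chi\ge0$ then satisfies $\chi\prec\chi^{1-\epsilon}$ at scale $1$. Since $\chi^{1-\epsilon}\le\eta^{-\epsilon}(\chi+\eta)$, we obtain:
\begin{itemize}
\item[(G4)] If $\eta\ge L^{-C}$, then $\chi\prec\chi+\eta$ at scale $L$.
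\end{itemize}

\subsection{A smooth vortex ring}

A function $h$ on $\R^3$ has \emph{order} $-j$ if $h\prec(1+|x|)^{-j}$ at scale $(1+|x|)^{-1}$.

\begin{lemma}\label{ring}
There are a vector field $\Psi$ of order $-1$, a function $P$ of order $-3$, and a compactly supported symmetric tensor $G\prec1$ (at scale $1$) with $\int G=0$, such that $H=\curl\curl\Psi$ satisfies
\begin{gather}
-\partial_3H+\dv(H\otimes H)+\nabla P=0,\qquad -\Delta H=\dv G,\label{ringeq}\\
\int_{\R^3}H\otimes H=c_1\,e_3\otimes e_3+c_2I\qquad\text{with }c_1>0 .\label{ringmean}
\end{gather}
\end{lemma}

\begin{proof}
We use the variational method of Fraenkel and Berger \cite{FB}, in Ni's five-dimensional form \cite{Ni}. On $\R^4\times\R$ let $\varrho$ be the norm of the first component, and let $F_*(s)=\int_0^sf_*$. Maximize
\[
\mathcal J(\phi)=\int\varrho^{-2}F_*(s_\phi),\qquad s_\phi=\varrho^2(\phi-\tfrac12)-1,
\]
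over the $O(4)$-invariant functions in a closed ball of $\dot H^1(\R^5)\subset L^{10/3}$. The ball is centred at $0$ and is so large that the supremum is positive. The integrand is $1$-Lipschitz in $\phi$ and is at most $(\phi-\frac12)_+\lesssim v^{10/3}$, where $v=(\phi-\frac14)_+$ is bounded in $H^1$.

By Steiner symmetrization, take a maximizing sequence that is nonnegative and symmetric decreasing in $x_5$. On a unit cube $Q$,
\[
\int_Qv^{10/3}\lesssim\|v\|_{L^{10/3}(Q)}^{4/3}\|v\|_{H^1(Q)}^2 .
\]
The first factor tends to zero uniformly as $Q$ goes to infinity, because $Q$ then has many disjoint rotated or translated copies on which the norm is at least as large. So the tails of $\mathcal J$ are uniformly small, and Rellich's theorem gives a maximizer. As $f_*(s_\phi)\not\equiv0$, it solves $-\Delta\phi=\gamma f_*(s_\phi)$ for some $\gamma>0$.

The right side is bounded and integrable, so $\phi$ is continuous and tends to $0$ at infinity. Hence the right side has compact support in $\{\varrho>0\}$, and $\phi$ is smooth. Moreover $\|\nabla^{j+1}\phi\|_\infty\le C\|\nabla^j[f_*(s_\phi)]\|_\infty$ for all $j$. This is the recursion behind (G3), so $\phi\prec1$ at scale $1$.

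Now regard $\phi$ as an axisymmetric function on $\R^3$ and put $H=\curl\big(\phi\,(-x_2,x_1,0)\big)$. Then
\[
\curl H=\gamma f_*(s_\phi)\varrho\,e_\theta,\qquad H-e_3=\varrho^{-1}\nabla s_\phi\times e_\theta,\qquad \curl H\times(H-e_3)=\gamma\nabla F_*(s_\phi).
\]
This gives the first equation in \eqref{ringeq}, with $P=H_3-\frac12|H|^2-\gamma F_*(s_\phi)$.

Outside a ball, $H$ is the gradient of a harmonic function. Subtracting the gradient of a cutoff of that function gives a compactly supported $M\prec1$ with $\curl M=\curl H$. Take $\Psi=(-\Delta)^{-1}M$ and $G=\cS M$. Then $H=\curl\curl\Psi$, $-\Delta H=\dv G$, and the stated orders follow. Also
\[
\int M=\tfrac12\int x\times\curl H=c_1e_3,\qquad c_1=\tfrac\gamma2\int\varrho^2f_*(s_\phi)>0 .
\]
Since $H-M$ is a gradient, \eqref{ringeq} shows that $\widehat{H\otimes H}(\kappa)\kappa-\kappa_3\widehat M(\kappa)$ is parallel to $\kappa$. Letting $\kappa\to0$ along rays, every vector is an eigenvector of $\int H\otimes H-c_1e_3\otimes e_3$. This proves \eqref{ringmean}.
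\end{proof}

\subsection{Directions}

Call a unit vector $\xi$ \emph{Diophantine} if $|k\cdot\xi|\ge c|k|^{-2}$ for all $k\in\Z^3\setminus\{0\}$. For nonzero rationals $q_i$, the direction of $(q_1,q_22^{1/3},q_34^{1/3})$ is Diophantine, as one sees by taking norms in $\mathbb Q(2^{1/3})$. Such directions are dense. For the six axes through the vertices of an icosahedron, the matrices $\xi\otimes\xi$ form a basis of the symmetric matrices and sum to $2I$. Perturbing them, we fix Diophantine $\xi_1,\dots,\xi_6$ such that the $\xi_i\otimes\xi_i$ form a basis in which all coordinates of $I$ exceed $1/3$.

\section{The concentration lemma}

Let $\Omega\subset\T^3\times\R$ be open. Let $u$ be a smooth divergence-free field on $\Omega$, let $\Theta:\Omega\to\T^3$ be a smooth phase, and let $\xi$ be one of the $\xi_i$. Put
\[
D_t=\partial_t+u\cdot\nabla,\qquad \cL w=D_tw+w\cdot\nabla u-\Delta w .
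\]
For divergence-free $w$ we have $\cN(u+w)=\cN(u)+\cL w+\dv(w\otimes w)$.

A \emph{profile} is a smooth function $f(z,y)=\sum_kf_k(z)e^{ik\cdot y}$ on $\Omega\times\T^3$. We write $\av f=f_0$ and $f^\Theta(z)=f(z,\Theta(z))$. On profiles, $\partial^0$ and $\nabla^0$ denote derivatives at fixed $y$, while $\partial_t,\nabla,\dv,\curl,\cL,\cS$ are formed from the \emph{total} derivatives
\[
\partial=\partial^0+(\partial\Theta)\cdot\nabla_y .
\]
Total derivatives commute with each other, with $\av\cdot$, and with $f\mapsto f^\Theta$. On mode $k$ we have $\nabla=\nabla^0+i\kappa$, where $\kappa=(\nabla\Theta)^Tk$. If $w=\curl\curl\psi$, then
\begin{equation}\label{A}
\cL w=\dv\cA\psi,\qquad \cA\psi:=\partial_t\cS\psi+u\otimes w+w\otimes u-\nabla w-\nabla w^T .
\end{equation}
The tensor $\cA\psi$ is symmetric, and $\av{\cA\psi}=0$ if $\av\psi=0$.

Fix an integer $N$. Let $\mu_0,\Gamma,\lambda,\omega,b,\rho,F$ be functions on $\Omega$ with values in $[L^{-N},L^N]$, with $\rho\le1$. We call $(\mu_0,\Gamma)$ the \emph{slow scale} and $(\lambda/\rho,\omega/\rho)$ the \emph{fast scale}. Bounds are at the slow scale unless stated otherwise. For $k\neq0$ set
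\[
\sigma_k=\lambda^2|k|^2+\omega|k\cdot\xi| .
\]
Define two classes of profiles:
\begin{align*}
f\in\cF(A)&\iff f_k\prec A\,e^{-c\sqrt{\rho|k|}}\ \text{ for all }k,\\
w\in\cW(A)&\iff w_0=0\ \text{ and }\ w_k\prec A\,\sigma_k^{-1}e^{-c\sqrt{\rho|k|}}\ \text{ for all }k\ne0 .
\end{align*}
Fixed powers of $1+\rho|k|$ are absorbed by decreasing $c$. We assume the following.
\begin{itemize}
\item[(H1)] $u\prec\Gamma/\mu_0$, \ $\omega\prec\omega$, \ $\nabla\Theta\prec\lambda$, \ $|(\nabla\Theta)^{-1}|\lesssim1/\lambda$, \ and $D_t\Theta+\omega\xi\prec b$.
\item[(H2)] $L\mu_0\le\lambda$, \ $\Gamma/\mu_0\le\omega/\lambda$, \ $b\le\omega$, \ and $F\lesssim L^{-2}\lambda\omega\rho$.
\item[(H3)] $\Gamma+b|k|\lesssim L^{-1}(1+\rho|k|)^3\sigma_k$ for all $k\ne0$.
\item[(H4)] $\cD\in\cF(1)$ is a profile of linear maps on symmetric matrices, and $\av\cD$ is the identity.
\item[(H5)] $Z$ is a vector profile. Either $Z=0$, or $L\rho\le1$, $L^2\omega\rho^2\le\lambda^2$, and
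\[
Z_k\prec(\omega/\lambda)\,\rho^3\log L\;e^{-c\sqrt{L\rho|k|}} .
\]
\end{itemize}
Under these assumptions $\partial_t\Theta\prec\omega$, and $\nabla$ maps $\cF(A)$ to $\cF(A\lambda/\rho)$. The inequality $(\rho|k|)^j\le C^j(j!)^2e^{\frac c2\sqrt{\rho|k|}}$ and (G2) show that
\begin{equation}\label{eval}
f_k\prec A_ke^{-c\sqrt{\rho|k|}}\quad\Longrightarrow\quad f^\Theta\prec\sum_kA_ke^{-\frac c2\sqrt{\rho|k|}}\ \text{ at the fast scale}.
\end{equation}
In particular, $f\in\cF(A)$ gives $f^\Theta\prec A\rho^{-3}$ at the fast scale.

\begin{lemma}\label{conc}
Assume (H1)--(H5). Let $T\in\cF(L^N)$ be a symmetric tensor with $\av T=0$ and $\dv T\in\cF(F)$. Then there are profiles $\psi$, $w=\curl\curl\psi$, $p$, a symmetric profile $T^\flat$, and a symmetric tensor $E=E(z)$, such that
\begin{equation}\label{conceq}
\dv T+\cL w+\dv(w\otimes w+Z\otimes w+w\otimes Z)+\nabla p=\dv(\cD E+T^\flat).
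\end{equation}
They all vanish for $z$ outside the $z$-support of $T$. Moreover $E\prec L^{-1}F\rho/\lambda$, and at the fast scale
\[
w^\Theta\prec\frac{F\log L}{\omega\rho^2},\qquad (T^\flat)^\Theta\prec L^{-N}.
\]
\end{lemma}

\begin{proof}
\emph{1. Lattice sums.} As $k$ ranges over the lattice points in a ball of radius $J\ge1$, the $O(J^3)$ numbers $k\cdot\xi$ are $cJ^{-2}$-separated. If the ball contains $0$, one of these numbers is $0$. Ordering them by size gives, with sums over $k\neq0$,
\begin{equation}\label{sums}
\sum_{|k|\le J}\frac1{\sigma_k}\lesssim\frac{J^2\log2J}{\omega},\qquad
\sum_{|k-k'|\le J}\frac1{\sigma_k}\lesssim\frac1{\lambda^2}+\frac{J^2\log2J}{\omega},
\end{equation}
and
\begin{equation}\label{sums2}
\sum_{J\le|k|\le2J}\sigma_k^{-2}\lesssim\sum_{j\ge1}\big(\lambda^2J^2+c\,\omega jJ^{-2}\big)^{-2}\lesssim\frac1{\lambda^2\omega}.
\end{equation}
By \eqref{eval} and the first bound in \eqref{sums}, the asserted estimate for $w^\Theta$ holds for every $w\in\cW(F)$.

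\emph{2. Products.} Let $w\in\cW(F)$ and $w'\in\cW(A)$. We claim that
\begin{equation}\label{prod}
w\otimes w',\ \ Z\otimes w'\in\cF(L^{-1}A\rho/\lambda).
\end{equation}
In each convolution, extract a factor $e^{-\frac c2\sqrt{\rho|k|}}$ by subadditivity of the square root. For $w\otimes w'$, Cauchy--Schwarz and \eqref{sums2} bound what remains by
\[
FA\sum_{k\neq0}\sigma_k^{-2}e^{-c\sqrt{\rho|k|}}\lesssim\frac{FA\log L}{\lambda^2\omega}\lesssim\frac{\log L}{L^2}\,\frac{A\rho}\lambda .
\]
For $Z\otimes w'$, use the second bound in \eqref{sums} with $J=2^j/(L\rho)$, $j\geq0$. What remains is at most a constant times
\[
A\,\frac\omega\lambda\,\rho^3\log L\,\Big(\frac1{\lambda^2}+\frac{\log L}{L^2\rho^2\omega}\Big)\lesssim\frac{\log^2L}{L^2}\,\frac{A\rho}\lambda .
\]
This proves \eqref{prod}.

\emph{3. An approximate inverse.} Let $f\in\cF(A)$ be a vector profile with $\av f=0$. Put $\hat\sigma_k=|\kappa|^2-i\omega k\cdot\xi$. Then $\hat\sigma_k\prec\sigma_k$ and $|\hat\sigma_k|\approx\sigma_k$, so $1/\hat\sigma_k\prec1/\sigma_k$. Define real mean-zero profiles by
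\[
\psi_k=-\frac{f_k}{|\kappa|^2\hat\sigma_k},\qquad p_k=\frac{i\kappa\cdot f_k}{|\kappa|^2},\qquad w=\curl\curl\psi .
\]
Let $\Pi=I-\kappa\otimes\kappa/|\kappa|^2$. Replacing a factor $i\kappa$ by $\nabla^0$ gains $\mu_0/(\lambda|k|)\le1/L$. Hence $w\in\cW(A)$, and $w_k=-\hat\sigma_k^{-1}\Pi f_k$ modulo $\cW(A/L)$. Likewise $(\nabla p)_k=-(I-\Pi)f_k$ modulo $\cF(A/L)$. On mode $k$,
\[
\cL-\hat\sigma_k=\partial_t^0+u\cdot\nabla^0+\nabla u+ik\cdot(D_t\Theta+\omega\xi)-2i\kappa\cdot\nabla^0-i\dv\kappa-\Delta^0 .
\]
This operator multiplies a bound by at most $\Gamma+b|k|+\mu_0\lambda|k|\lesssim L^{-1}(1+\rho|k|)^3\sigma_k$. Therefore
\begin{equation}\label{inverse}
f+\cL w+\nabla p\in\cF(A/L).
\end{equation}

\emph{4. A finite iteration.} Let $Q(w)=w\otimes w+Z\otimes w+w\otimes Z$. For mean-zero $\psi,p$ and $w=\curl\curl\psi$, set
\[
T^*=T+\cA\psi+pI+Q(w)-\cD\av{Q(w)} .
\]
This tensor is symmetric and has mean zero. Start from $\psi=p=0$. Suppose that $w\in\cW(F)$ and $\dv T^*\in\cF(L^{-j}F)$. Apply step 3 to $f=\dv T^*$ and add the result to $(\psi,p)$. By \eqref{prod} and (H4), the changes in $Q$ and in $\cD\av Q$ lie in $\cF(L^{-j-1}F\rho/\lambda)$. Together with \eqref{inverse}, this gives $\dv T^*\in\cF(L^{-j-1}F)$ for the new pair.

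Stop after $6N$ steps and put $E=\av{Q(w)}$. Then $E\prec L^{-1}F\rho/\lambda$ by \eqref{prod}, and \eqref{conceq} holds with $T^*$ in place of $T^\flat$. Moreover $\dv T^*\in\cF(\lambda L^{-4N})$, and $T^*\in\cF(L^{C})$ by its definition.

\emph{5. From a small force to a small stress.} For symmetric $B$, the tensor
\[
(\inc B)_{ij}=\epsilon_{iab}\epsilon_{jcd}\partial_a\partial_cB_{bd}
\]
is symmetric and divergence free. Its leading part on mode $k$ is $-\kappa^\times B_k(\kappa^\times)^T$, where $\kappa^\times v=\kappa\times v$. If $T^*\in\cF(A)$, choose $B_0=0$ and $B_k=-|\kappa|^{-4}\kappa^\times T^*_k(\kappa^\times)^T$. Then $(\inc B)_k=\Pi T^*_k\Pi$ modulo $\cF(A/L)$. By symmetry, $T_k^*-\Pi T^*_k\Pi$ is linear in the vector
\[
T^*_k\kappa/|\kappa|=-i\big((\dv T^*)_k-\dv^0T^*_k\big)/|\kappa| ,
\]
with coefficients $\prec1$. Thus $T^*-\inc B\in\cF(L^{-4N}+A/L)$. This tensor is symmetric, has mean zero, and has the same divergence as $T^*$. A bounded number of repetitions gives $T^\flat\in\cF(L^{-4N})$. Since $\rho^{-3}\le L^{3N}$, we get $(T^\flat)^\Theta\prec L^{-N}$.

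All operations used are local in $z$, which proves the statement on supports.
\end{proof}

\section{The iteration}

Fix a bounded open time interval $I_*$. The parameters $(m,U,\eta)$ of a stage determine $\Lambda$ and $L$, and are subject to
\[
m\in\mathbb N,\quad m\ge20,\qquad U=\Lambda^m,\quad \Lambda=L^m,\qquad U^{-m}\le\eta\le\Lambda^{-3}.
\]

A \emph{tube} is a set $\cT=\{(x,t):t\in I_\cT,\ |x-X(t)|<\ell(t)\}$, where $I_\cT$ is an open interval and
\begin{equation}\label{tube}
U/\Lambda\le L^3/\ell\le U,\qquad \dot X,\ \dot\ell\preceq U\ \text{ at scale }U/\ell .
\end{equation}
It carries the coordinates $\zeta=(x-X(t))/\ell(t)$ and $\tau=\int U/\ell\,dt$. Note that $|d\log\ell/d\tau|\le1$. Let $\cT[a_1,a_2]$ be the set where $|\zeta|\le a_1$ and $\tau$ is at distance at least $a_2$ from both ends of its range. The \emph{core} of $\cT$ is $\cT[\frac14,1]$.

A \emph{state} consists of a smooth solution of
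\[
\cN(u)+\nabla p=\dv R,\qquad \dv u=0,\qquad R=R^T\qquad\text{on }\T^3\times I_*,
\]
and finitely many disjoint tubes with weights $\alpha_\cT\in[\eta,1]$, such that
\begin{equation}\label{state}
u\preceq U,\qquad R\preceq\alpha U\mu\qquad\text{at scale }(\mu,U\mu).
\end{equation}
Here the functions $\mu$ and $\alpha$ are
\[
\mu=\begin{cases}L^3/\ell(t)&\text{in a tube},\\ U&\text{elsewhere},\end{cases}
\qquad
\alpha=\begin{cases}\alpha_\cT&\text{in the core of }\cT,\\ \eta&\text{elsewhere}.\end{cases}
\]

\begin{proposition}\label{step}
For each $m\ge20$ there is $U_\star(m)$ with the following property. Consider a state with parameters $(m,U,\eta)$ and $U\ge U_\star(m)$. Suppose that $\supp R$ and the tubes lie in $\T^3\times J$, where $J$ is a compact interval whose closed $1/U$-neighbourhood $J'$ lies in $I_*$. Let
\[
m'\in\{m,m+1\},\qquad U'=\Lambda U,\qquad \eta'=(U')^{-m'} .
\]
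Then there is a state $(u',R')$ with parameters $(m',U',\eta')$ such that:
\begin{enumerate}
\item[(a)] The new tubes and the supports of $u'-u$ and $R'$ lie in $\T^3\times J'$, and $u'-u$ has mean zero.
\item[(b)] $u'-u\preceq\Lambda^3\bar\alpha U'$ at scale $(U',U'^2)$, where $\bar\alpha=\alpha_\cT$ in each old tube $\cT$ and $\bar\alpha=\eta$ elsewhere.
\item[(c)] Each new tube is a \emph{child} or an \emph{orphan}. A child of an old tube $\cT$ is contained in $\cT$ and has weight $\min\{1,\Lambda^3\alpha_\cT\}$. An orphan has weight $\Lambda^3\eta$. At any fixed time, each old tube has at most $L^{28}$ children, and there are at most $U^4$ orphans.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition. The new values of $\Lambda$ and $L$ satisfy
\begin{equation}\label{newpar}
\Lambda'=\Lambda^{(m+1)/m'}\ge\Lambda,\qquad L^{0.95}\le L'\le L^{1.05}.
\end{equation}
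We apply Lemma~\ref{conc} with $N=2m^3$. All parameters below lie in $[L^{-N},L^N]$, and $L^{-N}\le\eta'/L$.

\subsection{Splitting the stress into disjoint rank-one pieces}\label{split}

Fix a tube $\cT$. Choose cutoffs $\chi_1,\chi_2$ with values in $[0,1]$, at unit scale in $(\zeta,\tau)$, such that
\[
\chi_1=1\text{ on the core},\quad \supp\chi_1\subset\cT[\tfrac12,\tfrac34],\qquad
\chi_2=1\text{ on }\cT[\tfrac23,\tfrac12],\quad\supp\chi_2\subset\cT[\tfrac34,\tfrac14].
\]
Let $\Omega$ be the interior of $\cT[\frac45,\frac15]$. In this subsection the slow scale is $(\mu_0,\Gamma)=(\mu,LU\mu)$.

\paragraph{Approximate Lagrangian coordinates.}
Take a partition of unity $\theta_n=\theta(L^4\tau-n)$, $n\in\Z$, with $\supp\theta\subset[-\frac34,\frac34]$. The window $\Omega\cap\{|L^4\tau-n|<1\}$ has duration $O(1/(LU\mu))$, and $\mu$ is comparable to a constant on it. Define $t_n$ by $L^4\tau(t_n)=n$, and on the window set
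\[
\Phi^{(0)}=x,\qquad \Phi^{(j+1)}=x-\int_{t_n}^tu\cdot\nabla\Phi^{(j)}\,dt' .
\]
The segments of integration stay in $\cT$. By induction, $\Phi^{(j)}-\Phi^{(j-1)}\prec L^{-j}/\mu$. Since $D_t\Phi^{(j)}=u\cdot\nabla(\Phi^{(j)}-\Phi^{(j-1)})$, the map $\Phi_n:=\Phi^{(m)}$ satisfies
\begin{equation}\label{Phi}
\nabla\Phi_n-I\prec L^{-1},\qquad D_t\Phi_n\prec U/\Lambda\le\mu .
\end{equation}
Put $\xi_{n,i}=(\nabla\Phi_n)^{-1}\xi_i$. Let $\gamma_{n,i}$ be the coordinate functionals of the basis $(\xi_{n,i}\otimes\xi_{n,i})_{i\le6}$. Then $\gamma_{n,i}\prec1$. For large $L$, their norms are bounded by an absolute constant and $\gamma_{n,i}(I)\ge\frac14$.

\paragraph{First use of the lemma.}
Fix twelve disjoint small closed balls in $\T^3$, indexed by $i$ and the parity of $n$. Let $\phi_{n,i}\ge0$ be a bump in the corresponding ball, with $\av{\phi_{n,i}}=1$. Then
\[
\cD E=\sum_{n,i}\theta_n\,\phi_{n,i}(y)\,\gamma_{n,i}(E)\,\xi_{n,i}\otimes\xi_{n,i}
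\]
satisfies (H4). Let $A=(\alpha_\cT\chi_1+\eta)U\mu$, and take $\xi=\xi_1$, $Z=0$, and
\[
\Theta_1=L^4(\zeta-L\tau\xi_1),\qquad \lambda=L\mu,\quad\omega=L^2U\mu,\quad b=LU\mu,\quad\rho=1,\quad F=\lambda A .
\]
We have $\nabla\Theta_1=\lambda I$ and $D_t\Theta_1+\omega\xi_1=\lambda(u-\dot X-\dot\ell\zeta)$. This gives (H1), and (H2) is immediate. Condition (H3) holds because $\Gamma=b=\omega/L$ and $\sigma_k\gtrsim\omega|k|^{-2}$.

Let $R_\cT=\chi_2R-C_0\alpha_\cT U\mu\chi_1I$, with a large absolute constant $C_0$. The added term only changes the pressure. By \eqref{state} and (G4), $R_\cT\prec A$. Apply Lemma~\ref{conc} to $T=R_\cT-\cD R_\cT$. It gives $E\prec A/L$ and a velocity $w_\cT:=w^{\Theta_1}$, supported in $\supp\chi_2$, with
\begin{equation}\label{w1}
w_\cT\prec\alpha_\cT\mu\quad\text{at scale }(L\mu,L^2U\mu).
\end{equation}
Adding $w_\cT$ to $u$ replaces the stress $\chi_2R$ by
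\begin{equation}\label{pieces}
-\sum_{n,i}\theta_n\,\phi_{n,i}(\Theta_1)\,g_{n,i}\;\xi_{n,i}\otimes\xi_{n,i}+(T^\flat)^{\Theta_1},\qquad g_{n,i}:=-\gamma_{n,i}(R_\cT+E).
\end{equation}
We have $|R|\le A$. So for large $C_0$, and then large $L$,
\begin{equation}\label{g}
g_{n,i}\prec A,\qquad g_{n,i}\ge A-C\eta U\mu .
\end{equation}

\paragraph{Boxes.}
Regard $\Theta_1$ as $\R^3$-valued. A \emph{box} is a nonempty set
\[
K=\{z\in\supp\chi_2:\ |L^4\tau-n|\le\tfrac34,\ \ \Theta_1(z)\in B\},
\]
where $B$ is one lift to $\R^3$ of the ball carrying $\phi_{n,i}$. Its diameter in $(\zeta,\tau)$ is $O(L^{-3})$. For two distinct boxes, either the indices $n$ differ by at least $2$, or the balls $B$ are a fixed distance apart. Hence in the metric
\[
d(z,z')=|x-x'|+LU|t-t'|
\]
a box is at distance $\gtrsim1/(L\mu(t_n))$ from all other boxes.

The sum in \eqref{pieces} therefore splits into smooth pieces $R_K=-a\,\xi_K\otimes\xi_K$, one for each box. Here $\xi_K=\xi_{n,i}$, and $a=\theta_n\phi_{n,i}(\Theta_1)g_{n,i}$ on $K$, extended by zero. By \eqref{g}, $g_{n,i}\prec|g_{n,i}|+\eta U\mu$. Applying (G4) to $\theta_n$ and $\phi_{n,i}$ gives
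\begin{equation}\label{a}
a\prec|a|+\eta U\mu\ \text{ at scale }(L^2\mu,L^3U\mu),\qquad -C\eta U\mu\le a\le C\alpha_\cT U\mu .
\end{equation}
Call a box \emph{inner} if it meets $\supp\chi_1$. An inner box lies in $\{\chi_2=1\}$, at a fixed $(\zeta,\tau)$-distance from its boundary. On the other boxes $A=\eta U\mu$.

\paragraph{Sites.}
Do this in every tube, and put $\bar u=u+\sum_\cT w_\cT$. Let $R_{\rm out}$ be the sum of $(1-\sum_\cT\chi_2)R$ and of the $R_K$ for all boxes that are not inner. Then $R_{\rm out}\prec\eta U^2$ at scale $(LU,L^2U^2)$.

The \emph{sites} are the inner boxes and the compact set $\supp R_{\rm out}$, which we call the outer site. To each site $K$ we attach constants $\mu,\alpha$, a direction $\xi$, a map $\Phi$, and a stress $R_K$:
\[
\begin{array}{l|ccccc}
&\mu&\alpha&\xi&\Phi&R_K\\\hline
\text{inner box in }\cT&\mu(t_n)&\alpha_\cT&\xi_i&\Phi_n&-a\,\xi_K\otimes\xi_K\\
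\text{outer site}&U&\eta&\xi_1&x&R_{\rm out}
\end{array}
\]
Let $d_K=1/(L^2\mu)$ and $\Omega_K=\{z:d(z,K)<3d_K\}$. An inner box $K$ is at distance $\gtrsim Ld_K$ from all other sites, and the outer site has the smallest $d_K$. So the sets $\Omega_K$ are pairwise disjoint. For an inner box, $\Omega_K$ lies in its window. We have obtained
\begin{equation}\label{bar}
\cN(\bar u)+\nabla\bar p=\dv\Big(\sum_{\text{sites }K}R_K+R^\flat\Big),\qquad
\bar u\prec U,\ \ R^\flat\prec L^{-N}\ \text{ at scale }(LU,L^2U^2).
\end{equation}

\subsection{Rings and their wakes}\label{rings}

Fix a site $K$ and work on $\Omega_K$. From now on $D_t$, $\cL$ and $\cA$ are formed with $\bar u$, and the slow scale is $(\mu_0,\Gamma)=(L^2\mu,L^3U\mu)$. By \eqref{state}, \eqref{Phi} and \eqref{w1}, for both kinds of site,
\[
\bar u\prec U,\qquad\nabla\Phi-I\prec L^{-1},\qquad D_t\Phi\prec\mu,\qquad R_K\prec\alpha U\mu .
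\]
Set
\begin{gather*}
\lambda=\lceil L^6\mu\rceil,\qquad V=L^{-6}\Lambda U,\qquad \Theta=\lambda(\Phi-Vt\xi),\qquad\omega=\lambda V,\qquad b=\lambda\mu,\\
r_0=\frac1{L^3V},\qquad a_0=(2\pi)^{-3}c_1V^2r_0^3\det\nabla\Theta,\qquad\alpha'=\min\{1,\Lambda^3\alpha\}.
\end{gather*}
Since $\lambda$ is an integer, $\Theta$ is well defined modulo $2\pi$ for the outer site as well. From $U/\Lambda\le\mu\le U$ and $\Lambda\ge L^{20}$ we get
\begin{equation}\label{num}
\lambda^3V\ge L^{12}(U\mu)^2,\qquad \lambda/V\lesssim L^{-8},\qquad a_0\approx\lambda^3V^2r_0^3\ge L^{15}\Lambda^{-3}U\mu .
\end{equation}

\paragraph{The radius.}
Call the site \emph{weak} if $\alpha\le\Lambda^{-3}$, and \emph{strong} otherwise. The outer site is weak. At a weak site put $r=r_0$.

A strong site is an inner box, and has $\alpha'=1$. There put $h=a/a_0$. By \eqref{a}, \eqref{num} and $\eta\le\Lambda^{-3}$, we have $h\prec1+|h|$ and $h\ge-1$. Let $\mathsf s\in[0,1]$ be a fixed cutoff function of $h$, equal to $0$ for $h\le1$ and to $1$ for $h\ge2$. Define
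\[
r=r_0\big(1+\mathsf s\,(h-1)\big)^{1/3}.
\]
Then $\mathsf s\prec1$, $r\prec r$, and $\mathsf s=0$ outside $K$. Where $h\le2$ we have $r\approx r_0$.

In both cases put $\rho=\lambda r$. We have $r_0^3\le r^3\lesssim r_0^3+U\mu/(\lambda^3V^2)$. With $\mu\geq U/\Lambda$ and \eqref{num}, this gives
\begin{equation}\label{r}
r\lesssim\frac1{L^2U},\qquad\lambda Vr^2\lesssim L^{-4},\qquad\rho=\Big(\lambda Vr^2\cdot\frac\lambda V\Big)^{1/2}\lesssim L^{-6}.
\end{equation}
The fast scale is $(1/r,V/r)$. Set
\begin{equation}\label{F}
F=\alpha'L^{-2}\lambda\omega\rho=\alpha'L^{-2}\rho^3V/r^2,\qquad\text{so that}\qquad Fr=\alpha'L^{-2}\lambda^3Vr^2\gtrsim\alpha'a_0 .
\end{equation}
Conditions (H1) and (H2) hold. So does (H3), because $b|k|\le L^{-6}\sigma_k$ and
\[
\sigma_k\ge\lambda^2|k|^2+c\lambda V|k|^{-2}\gtrsim(\lambda^3V)^{1/2}\ge L^3\Gamma .
\]

\paragraph{Symbol classes.}
Represent $y\in\T^3$ in $[-\pi,\pi]^3$. We write $f\in S^j(B)$ if $f\prec B(1+|y|/\rho)^{-j}$ as a function of $(z,y)$, at the slow scale in $z$ and at scale $(\rho+|y|)^{-1}$ in $y$. Under products, orders add and amplitudes multiply. Also $S^j(\rho B)\subset S^{j+1}(B)$. By (G2), $f\in S^0(B)$ implies $f^\Theta\prec B$ at the fast scale.

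If $f\in S^3(B)$, integrating by parts $j$ times in $y$ gives $f_k\prec B\rho^3\log L\cdot C^j(j!)^2(\rho|k|)^{-j}$. Optimizing over $j\ge0$,
\begin{equation}\label{SF}
S^3(B)\subset\cF(B\rho^3\log L).
\end{equation}
If $f$ vanishes for $|y|\le L\rho$, the same argument gives the decay factor $e^{-c\sqrt{L\rho|k|}}$. If $f$ is supported in $|y|\lesssim\rho$, there is no logarithm.

Fix a cutoff $\chi(y)$ equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$.

\begin{lemma}\label{block}
There are profiles $W=\curl\curl\psi$ and $p^0$, symmetric profiles $T^0,G^0$, and a symmetric $E^0=E^0(z)$, all vanishing for $z\notin K$, such that
\begin{equation}\label{blockeq}
\dv R_K+\cL W+\dv(W\otimes W)+\nabla p^0=\dv(T^0+E^0+G^0).
\end{equation}
They satisfy $\av{T^0}=0$, $T^0\in\cF(L^N)$, and
\[
\dv T^0\in\cF(F),\qquad E^0\prec Fr,\qquad W\in S^3(\alpha'V),\qquad G^0\in S^0(\alpha'V/r).
\]
Moreover $G^0$ is supported in $|y|\lesssim\rho$.
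\end{lemma}

\begin{proof}
At a weak site take $E^0=R_K$ and let everything else be zero. Indeed $\alpha U\mu=\alpha'\Lambda^{-3}U\mu\lesssim Fr$, by \eqref{num} and \eqref{F}.

At a strong site, choose $O(z)\in SO(3)$ with $O\prec1$ and $Oe_3=\xi_K/|\xi_K|$. This is possible because $\xi_K-\xi\prec1/L$. Put
\[
v=V|\xi_K|,\qquad x'=(\nabla\Theta)^{-1}y,\qquad Y=O^Tx'/r .
\]
Then $|Y|\approx|y|/\rho$. By (G2), a function of order $-j$ evaluated at $Y$ obeys the bounds of $S^j(1)$. With the fields of Lemma~\ref{ring}, define
\begin{gather*}
\psi^0=\mathsf s\,vr^2\chi\,O\Psi(Y),\qquad\psi=\psi^0-\av{\psi^0},\qquad W=\curl\curl\psi,\\
W^0=\mathsf s\,v\chi\,OH(Y),\qquad P^0=\mathsf s\,v^2\chi\,P(Y),\qquad G^0=\mathsf s\,vr^{-1}\,OG(Y)O^T,\\
\widetilde T=\cA\psi+W\otimes W+P^0I-G^0 .
\end{gather*}

\emph{The force.} Let $\nabla'$ be the gradient in $x'$ at fixed $z$. The total derivatives are
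\[
\nabla=\nabla'+\nabla^0,\qquad D_t=-V\xi_K\cdot\nabla'+e\cdot\nabla'+D_t^0,
\]
where $D_t^0=\partial^0_t+\bar u\cdot\nabla^0$ and $e=(\nabla\Phi)^{-1}D_t\Phi\prec\mu$. The operator $\nabla'$ maps $S^j(B)$ to $S^{j+1}(B/r)$. The operators $\nabla^0$ and $V^{-1}D_t^0$ map $S^j(B)$ to the smaller class $S^j(\lambda B)$, and $\nabla'\chi\in S^0(\lambda)$. Since $\psi^0$ and $\av{\psi^0}$ lie in $S^1(Vr^2)$, it follows that
\[
W=W^0+W^1,\qquad W^0\in S^3(V),\qquad W^1\in S^2(\rho V)\subset S^3(V).
\]

By \eqref{A}, $\dv\widetilde T=\cL W+\dv(W\otimes W)+\nabla P^0-\dv G^0$. Consider first the terms that involve only $W^0,P^0,G^0$, and in which every derivative is $\nabla'$ or $-V\xi_K\cdot\nabla'$ acting on a function of $Y$. By \eqref{ringeq}, the viscous ones cancel and the others sum to
\begin{equation}\label{lead}
\mathsf s\chi(\mathsf s\chi-1)\,v^2r^{-1}\,O\big[\dv(H\otimes H)\big](Y).
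\end{equation}
Write $\mathsf s\chi-1=(\mathsf s-1)+\mathsf s(\chi-1)$. On the support of $\mathsf s-1$ we have $Vr\approx L^{-3}$, so the first part of \eqref{lead} lies in $S^7(L^{-3}V/r^2)$. The second part is supported in $|y|\ge1$, so it lies in $S^3(\rho^4V^2/r)\subset S^3(\lambda V^2)$.

The remaining terms are $W\cdot\nabla\bar u$ and terms containing $W^1$, $e$, a slow derivative, or a derivative of $\chi$. The term $e\cdot\nabla'W$ and those coming from $\Delta W$ and $\dv G^0$ lie in $S^3(\lambda V/r)$. All others lie in $S^3(\lambda V^2)$. Now
\[
\lambda V/r=\rho\,V/r^2,\qquad\lambda V^2=(\lambda Vr^2)\,V/r^2 .
\]
Thus \eqref{r}, \eqref{SF} and \eqref{F} give $\dv\widetilde T\in S^3(L^{-3}V/r^2)\subset\cF(F)$. The same mapping rules give $\widetilde T\in S^0(V^2+V/r)$, and hence $\widetilde T\in\cF(L^N)$.

\emph{The mean.} We have $\av{\cA\psi}=\av{G^0}=0$. The tensor $W\otimes W-W^0\otimes W^0$ lies in $S^4(\rho V^2)$, so its mean is $\prec\rho^4V^2$. In $\av{W^0\otimes W^0}$, replacing $\chi$ by $1$ and integrating over all $y\in\R^3$ makes an error $\prec\rho^6V^2$. Since $dy=r^3\det\nabla\Theta\,dY$, \eqref{ringmean} yields
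\[
\av{\widetilde T}+R_K=P^1I+E^0,\qquad E^0=\big(\mathsf s^2(r/r_0)^3-h\big)\,a_0\,\xi_K\otimes\xi_K+E^1,
\]
with a scalar $P^1(z)$ and $E^1\prec\rho^4V^2$. The first term of $E^0$ vanishes where $h\geq2$, and is $\prec a_0\lesssim Fr$ elsewhere. Also $\rho^4V^2=(\lambda Vr^2)\lambda^3Vr^2\lesssim Fr$. So $E^0\prec Fr$. Take $T^0=\widetilde T-\av{\widetilde T}$ and $p^0=P^0-P^1$.
\end{proof}

\paragraph{Second use of the lemma.}
Let $\cD$ be multiplication by $c_\chi\rho^{-3}\chi(y/\rho)$, with the constant $c_\chi$ chosen so that the mean is one. Let
\[
Z=\big(1-\chi(y/(L\rho))\big)W,\qquad T=T^0+E^0-\cD E^0 .
\]
Conditions (H4) and (H5) follow from \eqref{r} and the remarks after \eqref{SF}. We have $\av T=0$ and $\dv T\in\cF(F)$, since $E^0\prec Fr$ and $\lambda/\rho=1/r$. Apply Lemma~\ref{conc} and add \eqref{conceq} to \eqref{blockeq}. For $v_K=(W+w)^\Theta$ and a suitable $p_K$, we obtain
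\begin{equation}\label{siteeq}
\dv R_K+\cL v_K+\dv(v_K\otimes v_K)+\nabla p_K=\dv(R_K^\sharp+R_K^\flat),
\end{equation}
where $R_K^\flat=(T^\flat)^\Theta$ and
\[
R_K^\sharp=\big(G^0+\cD(E^0+E)+(W-Z)\otimes w+w\otimes(W-Z)\big)^\Theta .
\]
All these fields are supported in $K$. At the fast scale, Lemma~\ref{conc} and \eqref{eval} give
\[
w^\Theta\prec\frac{\alpha'}{Lr}\le\alpha'L^2V,\qquad \big(\cD(E^0+E)\big)^\Theta\prec Fr\rho^{-3}\le\alpha'V/r .
\]
Therefore
\begin{equation}\label{out}
v_K\prec\alpha'L^2V,\qquad R^\sharp_K\prec\alpha'V/r,\qquad R_K^\flat\prec L^{-N}\qquad\text{at scale }(1/r,V/r),
\end{equation}
and
\begin{equation}\label{supp}
\supp R_K^\sharp\subset\{z\in K:\ \operatorname{dist}(\Theta(z),2\pi\Z^3)\le2L\rho(z)\}.
\end{equation}

\subsection{The new state}

Put
\[
u'=\bar u+\sum_Kv_K,\qquad R'=R^\flat+\sum_K(R_K^\sharp+R_K^\flat).
\]
The sites are disjoint, so \eqref{bar} and \eqref{siteeq} give $\cN(u')+\nabla p'=\dv R'$. The increment $u'-u$ is a curl, so it is divergence free and has mean zero.

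\paragraph{The new tubes.}
Fix a site $K$, and recall that $\nabla\Theta=\lambda(I+O(1/L))$ on $\Omega_K$. Each component of
\[
\{z:\ \Theta(z)\in2\pi\Z^3,\ \ d(z,K)<2d_K\}
\]
is the graph of a solution of $\dot X=-(\nabla\Theta)^{-1}\partial_t\Theta$ over an open interval. Its endpoints are at distance $2d_K$ from $K$. At a common time, different graphs are $\gtrsim1/\lambda$ apart. Keep the graphs that come within $d_K$ of $K$. Each lasts a time $\gtrsim d_K/V$, so there are finitely many. Around each of them place a tube of weight $\alpha'\geq\eta\geq\eta'$, with
\[
\mu'(t)=\frac L{r(X(t),t)},\qquad\ell'(t)=\frac{L'^3}{\mu'(t)} .
\]
By \eqref{newpar} and \eqref{r},
\begin{equation}\label{sizes}
L^{1.8}r\le\ell'\le L^{2.2}r\ll1/\lambda\ll d_K,\qquad L^3U\lesssim\mu'\le L^4V=U'/L^2 .
\end{equation}
So these tubes are disjoint and lie in $\Omega_K$. Since $|\nabla\log r|\lesssim\lambda$, the function $r$ is comparable to $r(X(t),t)$ on each cross-section.

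We check \eqref{tube}. First, $U'/\Lambda'\le U\le\mu'\le U'$. By (G3) and (G2), $\dot X\prec V$ and $\ell'\prec\ell'$ at scale $\lambda V$. As $\lambda\ell'\le1$ and $V=L^{-6}U'$, it follows that $\dot X,\dot\ell'\preceq U'$ at scale $U'/\ell'$.

Next, let $(x,t)\in\supp R_K^\sharp$. By \eqref{supp} and the inverse function theorem, there is $X$ with $\Theta(X,t)\in2\pi\Z^3$ and $|x-X|\le CLr$. This point lies on a kept graph, and $CLr\le\ell'/4$. The time from $t$ to either end of the graph is $\gtrsim d_K/V$, which is much larger than $\sup\ell'/U'$. Thus \emph{$R_K^\sharp$ is supported in the cores of the new tubes of $K$}.

\paragraph{The bounds.}
Extend $\mu'$ by the value $U'$ outside the new tubes. By \eqref{sizes}, $\mu'\gtrsim L^3U$ everywhere, and $\mu'\gtrsim L/r$ on each site. So the scale $(\mu',U'\mu')$ exceeds each scale in \eqref{w1}, \eqref{bar} and \eqref{out} by a factor $\gtrsim L$. The amplitudes also have such a factor to spare:
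\[
U+L^2V\le U'/L,\qquad \alpha'V/r\le\alpha'U'\mu'/L,\qquad L^{-N}\le\eta'U'\mu'/L .
\]
All constants depend only on $m$. For $U\ge U_\star(m)$ they are absorbed by these factors, and we obtain \eqref{state} for $(u',R')$, with $\preceq$. In the same way \eqref{w1} and \eqref{out} give (b). Each $\Omega_K$ lies in $\T^3\times J'$, which gives (a).

Finally, call a new tube a child of $\cT$ if its site is an inner box of $\cT$, and an orphan if its site is the outer one. At a fixed time, the balls of radius $c/\lambda$ about the centres of the children of $\cT$ are disjoint and lie in the cross-section of $\cT$. Their number is $\lesssim(L^6\mu\ell)^3=L^{27}$. The number of orphans is at most $\lceil L^6U\rceil^3\le U^4$. This proves (c), and completes the proof of Proposition~\ref{step}. \qed

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{The initial state.} We may assume $2\delta<t_+-t_-$. Let $\theta^-(t)$ be a cutoff equal to $1$ for $t\le t_-+\delta/2$ and to $0$ for $t\ge t_-+3\delta/4$. Define $\theta^+$ symmetrically near $t_+$. Put
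\[
u_0=\theta^-u^-+\theta^+u^+,\qquad
R_0=\sum_\pm\Big(\dot\theta^\pm\,\cS(-\Delta)^{-1}u^\pm+\big((\theta^\pm)^2-\theta^\pm\big)u^\pm\otimes u^\pm\Big).
\]
Then $\cN(u_0)+\nabla p_0=\dv R_0$ for some $p_0$, and $R_0$ is supported in times $J_0=[t_-+\delta/2,t_+-\delta/2]$. Let $I_*=(t_-+\delta/4,t_+-\delta/4)$.

A smooth periodic solution of \eqref{NS} is real analytic in $(x,t)$ in the interior of its time interval \cite{FT}. Hence $u_0,R_0\prec1$ at scale $(1,1)$ on $\T^3\times I_*$, with a constant depending on $u^\pm$ and $\delta$. So for all large $U_0$, the pair $(u_0,R_0)$ is a state with no tubes and with parameters $m_0=20$, $U_0$, and $\eta_0=\Lambda_0^{-3}=U_0^{-3/20}$.

\emph{The sequence.} Take $U_0\geq U_\star(20)$ and set $U_{q+1}=\Lambda_qU_q$. Let $m_{q+1}=m_q+1$ if $U_{q+1}\ge U_\star(m_q+1)$, and $m_{q+1}=m_q$ otherwise. Then $U_q\ge U_\star(m_q)$ for all $q$. By \eqref{newpar}, $U_q\ge\Lambda_0^qU_0$, and therefore $m_q\to\infty$. For large $U_0$ we have $\sum_q1/U_q<\delta/8$.

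Proposition~\ref{step} now produces states $(u_q,R_q)$, with $\eta_q=U_q^{-m_q}$ for $q\ge1$. All changes occur in a fixed compact subinterval of $I_*$. We extend $u_q$ by $u_0$, and $R_q$ by $0$, to $[0,T]$. Since $\prod_{i<q}\Lambda_i=U_q/U_0$ and $L_i=\Lambda_i^{1/m_i}$,
\[
\Lambda_q=U_q^{o(1)},\qquad\prod_{i\le q}L_i=U_q^{o(1)}\qquad(q\to\infty).
\]

\emph{The total weight.} Let $S_q$ be the supremum over $t$ of the sum of the weights of the stage-$q$ tubes present at time $t$. Each such tube is, or descends from, an orphan created in a step $i\to i+1$ with $i<q$. That orphan is present at the same time. By Proposition~\ref{step}(c), for every $\epsilon\in(0,1)$,
\[
S_q\le\Big(\prod_{i<q}L_i^{28}\Big)\sum_{i<q}U_i^4\min\{1,\eta_iU_q^3\}
\le U_q^{3\epsilon+o(1)}\sum_{i\ge0}U_i^4\eta_i^{\epsilon}.
\]
The last series converges because $m_i\to\infty$. Hence $S_q\le U_q^{o(1)}$.

\emph{Convergence.} A cross-section of a stage-$q$ tube has volume $\lesssim(L_q^3\Lambda_q/U_q)^3=U_q^{-3+o(1)}$. By Proposition~\ref{step}(b), for $s\in\{0,1,2\}$ and $1\le p<3$,
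\[
\|u_{q+1}-u_q\|_{C_tW^{s,p}}\lesssim\Lambda_q^3U_{q+1}^{1+s}\big(\eta_q+S_qU_q^{-3/p+o(1)}\big)\le U_q^{\,1+s-3/p+o(1)} .
\]
The implicit constant is independent of $q$, since (b) is a $\preceq$ bound. By interpolation the estimate holds for all $0\le s\le2$. The $U_q$ grow at least geometrically, so the increments are summable whenever $s<3/p-1$. Thus $u_q$ converges to some $u\in\cX_T$, in particular in $C_tL^2$. By \eqref{state},
\[
\|R_q\|_{C_tL^1}\lesssim U_q^2\big(\eta_q+S_qU_q^{-3+o(1)}\big)\longrightarrow0 .
\]
So $u$ is a weak solution. It equals $u_0$ outside $I_*$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $v^0,v^1\in L^2_\sigma$ be smooth. For small $\delta$, local existence gives smooth solutions $u^-$ on $[0,\delta]$ and $u^+$ on $[T-\delta,T]$, with $u^-(0)=v^0$ and $u^+(T-\delta)=v^1$. Moreover $u^+(T)\to v^1$ as $\delta\to0$. Theorem~\ref{main} with $t_-=0$ and $t_+=T$ gives a weak solution $u\in\cX_T$ with $u(0)=v^0$ and with $u(T)$ arbitrarily close to $v^1$. This proves (a), (b), and the sufficiency in (c).

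If $s\ge0$ and $s\ge3/p-1$, then $W^{s,p}(\T^3)\subset L^3(\T^3)$. By the result quoted in the introduction, every weak solution in $C_tW^{s,p}$ then satisfies $\|u(T)\|_{L^2}\le\|u(0)\|_{L^2}$. So this class is not flexible.
\end{proof}

\end{document}
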